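# Automorphisms of K3 surfaces never have maximal real entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be an automorphism of positive entropy of a K3 surface $X$, both defined over $\mathbb R$. We prove that the entropy of $f$ on $X(\mathbb R)$ is strictly smaller than its entropy on $X(\mathbb C)$. It follows that, among compact Kähler surfaces, equality occurs only on rational surfaces.

## 1. Introduction

Festi, Garbagnati, van Geemen and van Luijk [FGGL] made the Cayley–Oguiso automorphism explicit on a determinantal quartic over $\mathbb Q$. They plotted its real orbits and determined the Galois orbits of its points of period two. How much of the dynamics of such a map can be seen on the real locus?

Let $X$ be a compact Kähler surface with a real structure, and let $f$ be a real automorphism of positive entropy. Put
$$\rho(f)=h_{\rm top}(f|_{X(\mathbb R)})\,/\,h_{\rm top}(f)\in[0,1].$$
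The following was known.

* On rational surfaces the value $\rho=1$ occurs (Bedford–Kim [BK]). All periodic points can even be real (Diller–Kim [DK]).
* On K3 surfaces, Kummer examples give $\rho=1/2$, and $\rho$ can be arbitrarily small (Moncet [Mo1]).
* Cantat's ICM problem list [Ca3] asks about the possible values for K3 surfaces. Cohen [Co] found the first example with $\rho>1/2$, and recorded as open whether $\rho=0$ or $\rho=1$ can occur.
* Cao [Cao] recently showed that $\rho=0$ occurs on a K3 surface.

We settle the remaining case $\rho=1$, with no assumption on the Picard group, on the topology of $X(\mathbb R)$, or on hyperbolicity.

**Theorem 1.** *Let $f$ be a real automorphism of positive entropy of a real K3 surface $X$, and let $\mu$ be its measure of maximal entropy. Then $\mu(X(\mathbb R))=0$ and*
$$h_{\rm top}(f|_{X(\mathbb R)})<h_{\rm top}(f).$$

**Corollary 2.** *If a real compact Kähler surface has a real automorphism of positive entropy with $\rho=1$, then the surface is rational.*

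**Corollary 3.** *In Theorem 1, the proportion of real points among the saddle fixed points of $f^n$ tends to $0$. The Cayley–Oguiso automorphism of a determinantal quartic over $\mathbb Q$ of geometric Picard number two has only finitely many totally real periodic points.*

**Idea of the proof.** Suppose that $\mu$ is carried by $X(\mathbb R)$. Since $f$ preserves volume, the stable Green current $T^+$ accumulates on the non-real parts of unstable manifolds. It cannot cross them, so some of its mass runs parallel to them. We follow this mass towards the real axis and magnify it with $f^n$. Harmonic measure limits how fast it can drift away from the unstable manifold.

Recurrence then gives an inequality between harmonic measure exponents: unstable slices must be thicker than stable slices, by at least the entropy. The same argument for $f^{-1}$ gives the opposite conclusion.

We write $D(z,r)$ for a disc, $D_r=D(0,r)$, and normalize $dd^c\log|z|=\delta_0$. The constants $C,c>0$ and $\theta,\alpha\in(0,1)$ may change from line to line.

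## 2. The Green currents

Let $X$ and $f$ be as in Theorem 1, with $h_{\rm top}(f)=\log d$. We use the following results; see [Ca1], [Ca2], [DS], [Du].

**(F1)** There are nef classes $\eta_\pm\in H^{1,1}(X,\mathbb R)$ with $f^*\eta_\pm=d^{\pm1}\eta_\pm$ and $\eta_+\cdot\eta_-=1$. The eigenvalues $d^{\pm1}$ are simple and Galois conjugate. The class $\eta_\pm$ contains a unique closed positive current $T^\pm$, which has continuous local potentials.

**(F2)** The measure $\mu=T^+\wedge T^-$ is ergodic and is the unique measure of maximal entropy.

**(F3)** If $X$ is projective, there are finitely many periodic curves, and every saddle periodic point outside them lies in $\operatorname{supp}\mu$.

The *slice* of $T^\pm$ on a holomorphic disc is $dd^c$ of the restricted potential. It depends continuously on the disc.

Let $\Omega$ be a non-zero real holomorphic 2-form. Then $f^*\Omega=\pm\Omega$. Let $N$ be the smallest rational subspace of $H^2(X,\mathbb R)$ containing $\eta_-$. It contains $\eta_+$, and it is orthogonal to $\Omega$ because $\pm1$ are not eigenvalues on $N$. Hence $N\subset{\rm NS}(X)_{\mathbb R}$, and $X$ is projective.

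A curve orthogonal to $\eta_++\eta_-$ is orthogonal to $\eta_-$, hence to $N$. Since the walls of the nef cone are locally finite in the positive cone, all classes of $N$ near $\eta_++\eta_-$ are nef and big. By [SD] there are morphisms $\pi_i:X\to\mathbb P^{k_i}$, birational onto their images, such that the classes of $\omega_i=\pi_i^*\omega_{FS}$ form a rational basis of $N$ and
$$T^\pm=\sum_i c_i^\pm\omega_i+dd^cg^\pm,\qquad c_i:=c_i^++c_i^->0,\qquad g^\pm\text{ continuous}.\tag{1}$$
Put $\pi=(\pi_i)_i$.

On the orthogonal complement of $\eta_+$ and $\eta_-$ in $H^{1,1}$, the map $f^*$ is an isometry of a definite form. A telescoping sum therefore gives, for every smooth closed real $(1,1)$-form $\omega$,
$$f^{n*}\omega=(\omega\cdot\eta_-)\,d^n\,T^++\omega_n'+dd^c\varphi_n,\qquad \|\omega_n'\|_\infty=O(1),\quad\|\varphi_n\|_\infty=O(n).\tag{2}$$

The next lemma uses a normality argument of Dinh–Sibony and Moncet; see [DS], [Mo2].

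**Lemma 4.** $\operatorname{supp}T^+=\operatorname{supp}T^-$.

*Proof.* On a ball relatively compact in $U=X\setminus\operatorname{supp}T^+$, formula (1) gives $\sum c_if^{n*}\omega_i=dd^cv_n$, with $v_n$ uniformly bounded for $n\ge0$. On a smaller ball, each $f^{n*}\omega_i$ has bounded mass, hence a potential $v_{n,i}$ that is bounded in $L^1$ and bounded above.

The pluriharmonic functions $\sum c_iv_{n,i}-v_n$ are then locally bounded, so each $v_{n,i}$ is locally bounded too. The map $\pi_if^n$ has a holomorphic lift to $\mathbb C^{k_i+1}$ of norm $e^{v_{n,i}}$. Thus $(\pi f^n)_{n\ge0}$ is locally equicontinuous on $U$.

Let $\mathcal C$ be a curve outside which $\pi$ is an isomorphism onto its image. Let $z$ be a recurrent point in a given compact subset of $U\setminus\mathcal C$. On a ball of uniform radius about $z$, a subsequence $f^{n_k}$ converges to a map $F$ with $F(z)=z$, with uniformly bounded derivatives, and with $F^*\Omega=\pm\Omega$. So its image contains a ball of uniform radius about $z$. Since
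$$F^*T^-=\lim d^{-n_k}T^-=0,$$
the current $T^-$ vanishes on that ball.

Recurrent points are dense because $f$ preserves volume, and $T^-$ does not charge curves. So $T^-=0$ on $U$. The other inclusion is symmetric. ∎

**Lemma 5.** *There are $C$ and $\alpha$ with the following property. If $\psi:\mathbb C\to X$ is holomorphic and $\psi^*T^-=0$, then $\tau=\psi^*T^+$ satisfies*
$$\tau(D(z,r))\le C(r/R)^\alpha\,\tau(D(z,R))\qquad(z\in\mathbb C,\ r\le R).$$

*Proof.* It suffices to find $A$ such that $\tau(D(z,Ar))\ge2\tau(D(z,r))$ always holds. Suppose there is none. After reparametrizing and composing with iterates of $f$, we get maps $\psi_j$ with
$$1\le\tau_j(D_1)\le\tau_j(D_{A_j})\le2d,\qquad A_j\to\infty.$$
Put $a_{ij}(r)=\int_{D_r}\psi_j^*\omega_i$. Jensen's formula and (1) give, uniformly in $j$ and $t<t'$,
$$\int_t^{t'}\Big(\tau_j(D_r)-\sum_ic_i^+a_{ij}(r)\Big)\frac{dr}r=O(1),\qquad\int_t^{t'}\sum_ic_i^-a_{ij}(r)\frac{dr}r=O(1).\tag{3}$$
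As $c_i>0$, the areas $a_{ij}(A_j/2)$ are bounded. So there are $1\le t_j<t_j'\le A_j/2$ with $t_j'/t_j\to\infty$ and $a_{ij}(t_j')-a_{ij}(t_j)\to0$ for all $i$.

By the length–area inequality, some circle in this annulus has image under $\pi\psi_j$ of length tending to $0$. Filling that image with a small disc produces a sphere. Hence, along a subsequence, $a_{ij}(t_j)$ tends to an integer $\delta_i$.

By (3), $\sum c_i^-\delta_i=0$ and $\sum c_i^+\delta_i\ge1$. So the rational linear form $[\omega_i]\mapsto\delta_i$ on $N$ is non-zero and vanishes at $\eta_-$. This contradicts the definition of $N$. ∎

## 3. Horseshoes and their slices

From here to the end of Section 5 we assume, for a contradiction, that
$$\operatorname{supp}\mu\subset X(\mathbb R).\tag{R}$$

A *horseshoe* is an infinite, compact, totally disconnected, transitive, locally maximal hyperbolic set of $f$. It is conjugate to an irreducible subshift of finite type of positive entropy. Horseshoes exist, by Katok's theorem [Ka] applied to $f|_{X(\mathbb R)}$. We use the following standard consequence of shadowing; see [An].

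**(H)** Every infinite, compact, totally disconnected, chain transitive hyperbolic set lies in a horseshoe.

This applies to the union of two intersecting horseshoes. It also applies to a horseshoe together with the orbit of a transverse intersection of its stable and unstable manifolds.

The dynamics on periodic curves has zero entropy, so these curves meet a horseshoe in a nowhere dense subset. By (F3) and (R), **every horseshoe lies in $X(\mathbb R)$.**

Let $\Lambda$ be a horseshoe. Its unstable manifolds have real injective parametrizations $\psi^u_x:\mathbb C\to W^u(x)$, continuous in $x\in\Lambda$, with
$$\psi_x^u(0)=x,\qquad f\psi^u_x(u)=\psi^u_{fx}(\lambda(x)u),\qquad|\lambda(x)|>1.$$
Backward iteration shows that $(\psi^u_x)^*T^-=0$. Define
$$\tau_x=(\psi_x^u)^*T^+,\qquad K^u(x)=\operatorname{supp}\tau_x,\qquad L^u_\Lambda(x)=(\psi^u_x)^{-1}(\Lambda).$$
Let $Y(x)$ be the set of $u$ at which $\psi_x^u$ meets some $W^s(y)$, $y\in\Lambda$, transversally. Define $\psi^s_x$, $K^s(x)$ and $L^s_\Lambda(x)$ in the same way for $f^{-1}$. Every statement below has a counterpart for $f^{-1}$.

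**Lemma 6.** *Let $x\in\Lambda$.*

(a) *$L^u_\Lambda(x)\subset K^u(x)$ and $W^u(x)\subset\operatorname{supp}T^+$.*

(b) *$K^u(x)\subset\mathbb R$.*

(c) *A bounded subharmonic function $q\ge0$ on an open set $V\subset\mathbb C$ that vanishes on $Y(x)\cap V$ also vanishes on $K^u(x)\cap V$.*

*Proof.* (a) The area of the $n$-th image of an unstable disc centred on $\Lambda$ grows exponentially, because $\Lambda$ has positive entropy. If the slice of $T^+$ vanished on a slightly larger disc, this area would be $O(n)$ by (2). This proves the first inclusion.

Take a small disc transverse to $W^u(x)$. By the inclination lemma, its backward iterates contain discs accumulating on a local stable manifold of $\Lambda$. There the slice of $T^-$ is non-zero, so it is non-zero on the original disc. Hence $W^u(x)\subset\operatorname{supp}T^-$, and Lemma 4 applies.

We prove (b) and (c) in three steps.

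*Step 1: a function $q$ as in (c) vanishes $\tau_x$-almost everywhere on $V$.* In a small bidisc, let $S$ be the average of the local stable discs of $\Lambda$ with respect to a transverse probability measure that gives mass $O(r^\alpha)$ to intervals of length $r$. Then $S=dd^cg$ with $g$ continuous. By (a) for $f^{-1}$, there is a cutoff function $\zeta\ge0$ with $\int\zeta S\wedge T^->0$.

Let $\chi\ge0$ be a test function on $V$. Put
$$\varphi=\chi q,\qquad F_n=f^n\psi_x^u,\qquad R_n=d^{-n}F_{n*}(\varphi[\mathbb C]).$$
Here $d\varphi\in L^2$, the measure $dd^c\varphi$ is finite, and $F_n$ has area $O(d^n)$ on $\operatorname{supp}\chi$. By Cauchy–Schwarz, $dR_n\to0$. By (2), every limit of $R_n$ has class $(\int\varphi\,d\tau_x)\eta_-$. So $R_n\to(\int\varphi\,d\tau_x)T^-$ by (F1).

The measures $d^{-n}dd^c(\varphi\cdot\zeta\circ F_n)$ have bounded total variation. Approximating $g$ uniformly by smooth functions, we therefore obtain
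$$d^{-n}\int\varphi\,F_n^*(\zeta S)\longrightarrow\Big(\int\varphi\,d\tau_x\Big)\int\zeta S\wedge T^-.$$
A disc with an isolated tangency to one leaf is transverse, near that point, to all nearby disjoint leaves [BLS, Lemma 6.4]. Hence $F_n$ is tangent to only countably many leaves of $S$, and $F_n^*S$ is carried by $Y(x)$. The left side is therefore zero, which proves Step 1.

*Step 2: proof of (b).* By (H), each point of $\psi_x^u(Y(x))$ lies in a horseshoe, so it is real. Thus $Y(x)\subset\mathbb R$. Apply Step 1 to $q=1$ on $\mathbb C\setminus\mathbb R$.

*Step 3: proof of (c).* Let $z\in K^u(x)\cap V$ and $Q=\{q=0\}\cap\mathbb R$. Put $\beta=\alpha/2$, with $\alpha$ from Lemma 5. We claim that $Q\cap[z-r,z+r]$ has $\beta$-dimensional Hausdorff content at least $cr^\beta$ for all small $r$. By Frostman's lemma and Wiener's criterion, $Q$ is then not thin at $z$, and so $q(z)=0$.

Rescale so that $z=0$ and $r=1$. Suppose $Q\cap[-1,1]$ is covered by dyadic intervals of total weight $\sum|J|^\beta<\varepsilon$. Replace them by the maximal dyadic intervals $J$ that contain intervals of the cover of total weight at least $|J|^\beta$. The new cover is disjoint and has weight less than $\varepsilon$. Its members inside any interval of length $\ell$ have total weight at most $C\ell^\beta$.

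Write $AJ$ for the concentric dilate of $J$ by $A$, and put $e(J)=\tau_x(3J)/|J|^\beta$. By Lemma 5, $e$ is bounded on the cover. Fix a large $A$. If $J$ is in the cover and $AJ\subset[-1,1]$, then some member $J'$ meeting $AJ$ has $e(J')\ge cA^\beta e(J)\ge2e(J)$. Indeed, there are two cases.

* Some such $J'$ has $|J'|\ge A|J|$. Then $3J'$ contains the interval of length $|J'|$ concentric with $J$, and Lemma 5 gives the assertion.
* All such $J'$ are shorter than $A|J|$. Then their total weight is at most $C(A|J|)^\beta$. By Step 1, their total mass is at least $\tau_x(AJ)\ge cA^\alpha\tau_x(3J)$.

Start with a member near $0$ of positive mass and iterate. The intervals obtained are distinct, so the total displacement is at most $(A+1)\varepsilon$. For small $\varepsilon$ the process never stops, and $e$ is unbounded. This contradiction proves the claim. ∎

## 4. Harmonic measure exponents

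For a closed set $K\subset\mathbb R$ and $0<r<R$, put
$$\gamma(K;r,R)=\sup\{q(z):\ |z|\le r,\ q\text{ subharmonic on }D_R,\ 0\le q\le1,\ q|_{K\cap D_R}=0\}.$$
Put $\gamma=1$ if $r\ge R$. For $r<r'<R$,
$$r/R\le\gamma(K;r,R)\le\gamma(K;r,r')\,\gamma(K;r',R).\tag{4}$$
The lower bound comes from $q=|\operatorname{Im}z|/R$.

The sets $L^u_\Lambda(x)$ are uniformly perfect, uniformly in $x$, by bounded distortion. So are the sets $K^u(x)$, by Lemma 5. A uniformly perfect set has capacity at least $cr$ in each disc of radius $r$ centred on it, up to its diameter [Po]. Consequently these sets $K$ satisfy
$$\gamma(K-z;r,R)\le C(r/R)^\alpha,\qquad\gamma(K-z;2r,3r)\le1-c\qquad(z\in K).\tag{5}$$

Let $K(x)$ be either family, and let $\lambda_n(x)=\lambda(x)\cdots\lambda(f^{n-1}x)$. Put
$$a_n(x)=-\log\gamma(K(x);|\lambda_n(x)|^{-1},1).$$

This function is lower semicontinuous. To see this, let $x_j\to x$, and let $q$ be a subharmonic $L^1_{\rm loc}$ limit of nearly extremal functions for $K(x_j)$. Each point of $K(x)$ is a limit of points of $K(x_j)$, so $q$ vanishes on $K(x)$ by (5). Hartogs' lemma then gives the assertion.

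By (4) and equivariance, $a_{n+k}\ge a_n+a_k\circ f^n$. For an ergodic measure $\nu$ on $\Lambda$, Kingman's theorem defines
$$\kappa(K,\nu)=\sup_n\frac1n\int a_n\,d\nu=\lim_n\frac{a_n(x)}n\quad\text{a.e.}$$
Changing the radii by bounded factors does not change $\kappa$, so $\kappa$ does not depend on the normalization of $\psi_x^u$. The supremum formula shows that $\kappa$ is lower semicontinuous in $\nu$. Stable exponents are defined using $f^{-1}$. By (4), all these exponents satisfy
$$0\le\kappa\le\log\max_X\|Df^{\pm1}\|.\tag{6}$$

A *Markov pair* $(\Lambda,\nu)$ is a horseshoe with a fully supported finite-step Markov measure. We write $h(\nu)>0$ for its entropy.

**Proposition 7.** *For every Markov pair $(\Lambda,\nu)$ and $\varepsilon>0$, there is a Markov pair $(\Lambda',\nu')$ with $h(\nu')>h(\nu)-\varepsilon$ and $\kappa(L^u_{\Lambda'},\nu')>\kappa(K^u,\nu)-\varepsilon$.*

*Proof.* Each transverse intersection $\psi^u_x(u)=\psi_y^s(s)$, with $x,y\in\Lambda$, lies in a horseshoe containing $\Lambda$. By local maximality, this horseshoe also contains all such intersections with nearby parameters $(x,u,y,s)$. So countably many horseshoes suffice. By (H), there are horseshoes $\Lambda\subset\Lambda_1\subset\Lambda_2\subset\cdots$ with
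$$Y(x)\subset\bigcup_jL^u_{\Lambda_j}(x)\qquad\text{for all }x\in\Lambda.$$

Fix $x\in\Lambda$ and $r<1$. Take nearly extremal functions for $\gamma(L^u_{\Lambda_j}(x);r,1)$, and a subsequential limit $q$. By (5), $q$ vanishes on each $L^u_{\Lambda_j}(x)$. By Lemma 6(c), it vanishes on $K^u(x)$. Hence
$$\lim_j\gamma(L^u_{\Lambda_j}(x);r,1)\le\gamma(K^u(x);r,1).$$
Monotone convergence gives $\kappa(L^u_{\Lambda_j},\nu)>\kappa(K^u,\nu)-\varepsilon$ for some $j$. Put $\Lambda'=\Lambda_j$.

Mix $\nu$ with a small multiple of a fully supported invariant measure on $\Lambda'$, and let $\nu'$ be a Markov approximation of high order of the mixture. This approximation does not decrease entropy, and $\nu'$ is weakly close to $\nu$. Lower semicontinuity of $\kappa$ finishes the proof. ∎

The main step is the following inequality, proved in Section 5.

**Proposition 8.** *Every Markov pair satisfies $\kappa(L^s_\Lambda,\nu)+h(\nu)\le\kappa(K^u,\nu)$.*

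*Proof of Theorem 1.* If $\mu(X(\mathbb R))>0$, then (R) holds by ergodicity. Choose a Markov pair $(\Lambda,\nu)$ and $0<h_0<h(\nu)$. Proposition 7 for $f^{-1}$, followed by Proposition 8, gives a pair $(\Lambda',\nu')$ with
$$h(\nu')>h_0,\qquad\kappa(K^u,\nu')\ge\kappa(K^s,\nu)+h_0/2.$$
The same holds with $s$ and $u$ exchanged. Alternating the two constructions gives arbitrarily large exponents, contrary to (6). So $\mu(X(\mathbb R))=0$.

If $X(\mathbb R)\ne\emptyset$, the smooth map $f|_{X(\mathbb R)}$ has a measure of maximal entropy [Ne]. This measure is not $\mu$, so its entropy is less than $\log d$ by (F2). ∎

## 5. Proof of Proposition 8

Fix $(\Lambda,\nu)$. Unless a dependence is indicated, constants in this section depend only on this pair and on the charts chosen below.

### 5.1. Coordinates

Code $\Lambda$ by a fine Markov partition for which $\nu$ is one-step Markov. Let $\Sigma$ be the space of pasts $\xi=(\dots,\xi_{-1},\xi_0)$, with the measure induced by $\nu$. Let $\sigma$ delete the last letter. Let $Z_m(\xi)$ be the cylinder of pasts sharing the last $m$ letters of $\xi$. A subcylinder of depth $m+j$ has relative measure between $c^j$ and $C\theta^j$.

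Choose a point $x_\xi\in\Lambda$ with past $\xi$ and with a future depending only on $\xi_0$. After rescaling $\psi^u$ and $\psi^s$, there are real holomorphic charts $\Theta_\xi:D_9\times D_9\to X$, continuous in $\xi$, with
$$\Theta_\xi(u,0)=\psi^u_{x_\xi}(u),\qquad\Theta_\xi(0,s)=\psi^s_{x_\xi}(s).$$
Multiplying $s$ by a function of $u$, we arrange that $\Theta_\xi^*\Omega$ is a constant multiple of $du\wedge ds$ along $s=0$. We take the partition so fine that the points with past $\xi$ have $|u|\le1/10$.

If $w$ is a word of length $n$ that can follow $\xi$, then
$$\Theta_{\xi w}^{-1}f^n\Theta_\xi(u,s)=\big(A_w^{-1}(u)+O_n(s),\ j_ws+O_n(s^2)\big),\qquad A_w(u)=a_w\pm y_wu.\tag{7}$$
Here $a_w\in L^u_\Lambda(x_\xi)$, $|a_w|\le1/10$, and $c^n\le y_w\le\theta^n$. Because $f^*\Omega=\pm\Omega$, the factor $j_w$ is constant and $|j_w|\asymp y_w$.

Let $y_m(\xi)$ be the ratio associated with the last $m$ letters of $\xi$, viewed as following $\sigma^m\xi$. Thus $y_{m+n}(\xi w)=y_m(\xi)y_w$.

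For $m$ large and $\xi'\in Z_m(\xi)$, the local unstable manifold of $x_{\xi'}$ is a graph $s=b_{\xi'}(u)$ over $D_8$ in the chart $\Theta_\xi$. We call it the *leaf* $\xi'$. Distinct leaves are disjoint. Bounded distortion gives the usual estimates:

* If distinct words $w,w'$ of length $n$ have longest common prefix $v$, then $|a_w-a_{w'}|\asymp y_v$.
* If $\xi',\xi''$ share exactly their last $k$ letters, then $|b_{\xi'}(0)-b_{\xi''}(0)|\asymp y_k(\xi')$.

In particular, there are constants $c_0,C_0$ such that $B_m(\xi)=\{b_{\xi'}(0):\xi'\in Z_m(\xi)\}$ satisfies
$$L^s_\Lambda(x_\xi)\cap D_{c_0y_m(\xi)}\subset B_m(\xi)\subset D_{C_0y_m(\xi)/4}.\tag{8}$$

Nearby leaves are asymptotically horizontal. Uniformly in $\xi$ and in $\xi'\in Z_m(\xi)\setminus\{\xi\}$,
$$\sup_{u\in D_5}\big|b_{\xi'}(u)/b_{\xi'}(0)-1\big|\longrightarrow0\qquad(m\to\infty).\tag{9}$$
To prove this, let $m$ be the exact length of agreement. Let $b_k$ be the leaf $\sigma^k\xi'$ in the chart $\sigma^k\xi$. The function $-\log|b_k|$ is positive and harmonic. For $k\le m/2$, Harnack's inequality gives $|b_k|\le C\theta^m$ and $|b_k'/b_k|\le Cm$ on $D_6$.

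Follow the points of the leaf over $u$ and over $0$ backwards for $k=\lfloor m/2\rfloor$ steps, using (7) with $n=1$. The ratio of their $s$-coordinates changes by a factor $1+O(m\theta^m)$, and their $u$-coordinates end up $O(m\theta^m)$ apart. The bound on $b_k'/b_k$ now gives (9).

### 5.2. Tubes and their depth

Put $T_\xi=\Theta_\xi^*T^+$ and $\Delta=D(i,\frac12)\cup D(-i,\frac12)$. We measure the mass of $T^+$ in a non-real tube by
$$E(\xi,r)=\int_{\Delta\times D_r}T_\xi\wedge dd^c(|u|^2+|s|).$$
By Lemma 6(a), $E(\xi,r)>0$. It is lower semicontinuous in $\xi$, so
$$\inf_\xi E(\xi,r)>0\qquad\text{for each }r>0.\tag{10}$$
Also $E(\xi,r)\to0$ as $r\to0$, since products of currents with continuous potentials do not charge curves.

We next choose a scale for the depth of a tube. Given $\varepsilon>0$, there is a locally constant function $\phi>0$ on $\Sigma$ with $\int\phi\,d\nu>\kappa(L^s_\Lambda,\nu)-\varepsilon$ whose sums $\Phi_m=\sum_{j<m}\phi\circ\sigma^j$ satisfy
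$$\gamma\big(L^s_\Lambda(x_\xi);y_m(\xi),c_0y_{m'}(\xi)\big)\le C_\phi\,e^{\Phi_{m'}(\xi)-\Phi_m(\xi)}\qquad(m'<m).\tag{11}$$

Indeed, let $a_n$ now denote the functions defining $\kappa(L^s_\Lambda,\nu)$. For large $k$, the function $a_k/k$ is positive and lower semicontinuous. Choose a positive locally constant $\phi_0\le a_k/k$ with the required integral. Superadditivity, averaged over the $k$ possible offsets, gives
$$a_n\ge\sum_{j<n}\phi_0\circ f^{-j}-O(1).$$
Composing $\phi_0$ with a fixed negative iterate makes it a function $\phi$ of the past, and changes these sums by a bounded amount. The stable contraction over the last $m$ steps is comparable to $y_m(\xi)$, so (11) follows.

### 5.3. Potentials in the unstable variable

Let $I\subset[-4,4]$ be a finite union of non-degenerate closed intervals containing $L^u_\Lambda(x_\xi)\cap[-4,4]$. Let $G$ be the Green function of $U=D_4\setminus I$, extended by zero.

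Fix smooth probability measures $\beta_0$ and $\beta_1$, both invariant under conjugation. The first is supported in $D(\pm i,\frac23)$ and has positive density on $\overline\Delta$. The second is supported in $D(\pm i,\frac14)$.

Let $n$ be so large that all $y_w\le1/100$. For words $w$ of length $n$ following $\xi$, put
$$\beta_w=A_{w*}\beta_1,\qquad g_0=\int G(\cdot,z)\,d\beta_0(z),\qquad g_w=\int G(\cdot,z)\,d\beta_w(z),$$
$$p_w=\int g_w\,d\beta_0=\int g_0\,d\beta_w.$$
By symmetry and Harnack's inequality, $g_w\asymp p_w$ on $\Delta$ and $g_0\asymp p_w$ on $\operatorname{supp}\beta_w$. Comparison with a half-disc gives $g_0\ge c$ on $\Delta$.

**Lemma 9.** *The following hold with constants independent of $\xi$, $I$ and $n$.*

(a) *$\sum_wg_w\le C_*$ for a constant $C_*\ge1$.*

(b) *If $q$ is subharmonic on $D_4$, $0\le q\le1$ and $q|_I=0$, then $q\le Cp_w$ on $D(a_w,y_w)$. In particular, $p_w\ge cy_w$.*

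*Proof.* (a) The maximum $S$ of the sum is attained on some $\operatorname{supp}\beta_w$. Let $D=D(a_w,3y_w)$. If $\operatorname{supp}\beta_{w'}$ meets $D$, then $y_{w'}\le4y_w$ and $|a_w-a_{w'}|\le4y_w$. So $w'$ differs from $w$ only in a bounded number of final letters.

The Green potential in $D$ of $\sum\beta_{w'}|_D$ is therefore at most $C$. Subtracting it from $\sum g_{w'}$ leaves a subharmonic function that is at most $S$ on $D$ and at most $0$ on $L_\Lambda^u(x_\xi)\cap D$. By (5), $S\le(1-c)S+C$.

(b) We use a standard form of the Carleson estimate; compare [Ai]. Suppose $v\ge0$ is subharmonic, symmetric, and harmonic off $\mathbb R$, on a disc or annulus centred on $\mathbb R$. Fix a non-real point $z_0$ of this domain. On compact subsets, Harnack's inequality gives $v(z)\le C|\operatorname{Im}z|^{-C}v(z_0)$. For every $p>0$, the function $v^p$ satisfies the submean inequality over discs up to a constant. Taking $p$ small gives
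$$v\le Cv(z_0)\quad\text{on compact subsets}.\tag{12}$$

Let $\chi$ be a cutoff equal to $1$ on $D_2$ and supported in $D_3$. The function $1-\chi-\int G(\cdot,z')\,dd^c\chi(z')$ is harmonic on $U$ with boundary values $1-\chi$, so it dominates $q$.

Put $G^*(z,z')=G(z,z')+G(z,\overline{z'})$. For $z\in D(a_w,y_w)$, apply (12) in each variable, and then Harnack's inequality:
$$q(z)\le C\sup_{2\le|z'|\le3}G^*(z,z')\le CG^*(z,i)\le CG^*(a_w+iy_w,i)\le Cp_w.$$
The last assertion follows by taking $q=|\operatorname{Im}z|/4$. ∎

### 5.4. A barrier in the stable variable

Let $R=C_0y_m(\xi)$. Let $M_0$ be the harmonic measure of $\partial D_R$ in $D_R\setminus B_m(\xi)$, extended by zero.

**Lemma 10.** *For each $\delta>0$ there are $m_0$ and $\eta>0$, independent of $\xi$, with the following property. Suppose $m\ge m_0$ and $\mathcal G\subset Z_m(\xi)$ has relative measure at least $1-\eta$. Then there is a continuous plurisubharmonic function $M$ on $D_4\times D_R$ such that $|M(u,s)-M_0(s)|\le\delta$ and $dd^cM$ is an integral of leaves belonging to $\mathcal G$.*

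*Proof.* Rescale $s$ so that $R=1$. Then
$$M_0(s)=1+\int\log\Big|\frac{s-b}{1-bs}\Big|\,d\mathfrak m(b)$$
for a measure $\mathfrak m$ on $B_m(\xi)$, which we identify with $Z_m(\xi)$. By uniform perfectness, $M_0\le C\operatorname{dist}(\cdot,B_m(\xi))^\alpha$. Jensen's formula gives $\mathfrak m(D(s,r))\le Cr^\alpha$.

Split $Z_m(\xi)$ into cylinders $Z$ of depth $m+\ell$. Their images in $B_m(\xi)$ have diameter at most $C\theta^\ell$. Take $\eta$ so small that $\mathcal G$ fills half of each $Z$. By (9), take $m_0$ so large that $|b_{\xi'}(u)-b_{\xi'}(0)|\le\theta^\ell$ on $D_5$. Define
$$\mathfrak m'=\sum_Z\mathfrak m(Z)\,\nu(\,\cdot\,|Z\cap\mathcal G),\qquad M(u,s)=1+\int\log\Big|\frac{s-b_{\xi'}(u)}{1-b_{\xi'}(0)s}\Big|\,d\mathfrak m'(\xi').$$

The difference of two leaves is a non-vanishing holomorphic function on $D_5$, bounded by $1$. By Harnack's inequality, two leaves in different cylinders of depth $m+\ell+j$ stay $e^{-C(\ell+j)}$ apart over $D_4$. Hence the set
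$$\{\xi'\in Z:\ |s-b_{\xi'}(u)|<\tfrac12e^{-C(\ell+j)}\}$$
has relative measure at most $C\theta^j$. This uniform integrability shows that $M$ is continuous, and that
$$\int\log^+\frac1{|s-b_{\xi'}(u)|}\,d\nu(\xi'|Z\cap\mathcal G)\le C\ell.$$

Put $r=\theta^{\ell/2}$ and write $\log|z|=\log\max(|z|,r)-\log^+(r/|z|)$. The first term is $r^{-1}$-Lipschitz, so it contributes $O(r)$ to $M-M_0$. So do the denominators. The second term involves only cylinders within distance $Cr$ of $s$, so it contributes $O(\ell r^\alpha)$. Taking $\ell$ large proves the lemma. ∎

### 5.5. Propagation of mass

Say that a leaf *respects* $I$ if the slice of $T_\xi$ on it vanishes over $D_4\setminus I$. Call $I$ *admissible* for $\xi$ if the proportion of leaves in $Z_m(\xi)$ that respect $I$ tends to $1$ as $m\to\infty$. We need two facts.

**(A1)** Every leaf respects $[-4,4]$. This is Lemma 6(b).

**(A2)** For almost every $\xi$, each open neighbourhood $V$ of $K^u(x_\xi)\cap[-4,4]$ contains an admissible $I$.

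To prove (A2), consider the closed sets $\mathcal G_O=\{\xi':K^u(x_{\xi'})\cap O=\emptyset\}$, where $O$ is a finite union of open intervals with rational endpoints. By martingale convergence, almost every $\xi$ is a density point of each $\mathcal G_O$ that contains it.

Choose $O\supset[-4,4]\setminus V$ disjoint from $K^u(x_\xi)$. Let $I\subset V$ be a neighbourhood of $[-4,4]\setminus O$ in $[-4,4]$. As $\xi'\to\xi$, the affine parameter of the leaf $\xi'$ converges uniformly to $u$. So all $\xi'\in\mathcal G_O$ close to $\xi$ respect $I$, which proves (A2).

**Lemma 11.** *There are $n_0$ and $C_\phi'$ with the following property. Let $n\ge n_0$, let $I$ be admissible for $\xi$, and let $F$ be a non-empty set of words of length $n$ following $\xi$. Put $P=\sum_{w\in F}p_w$. For every sufficiently large $m$, there are $w\in F$ and $m_1$ such that*
$$E(\xi w,y_{m_1}(\xi w))\ge E(\xi,y_m(\xi)),$$
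$$\Phi_{m_1}(\xi w)\ge\Phi_m(\xi)+\Phi_n(\xi w)+\log P-C_\phi'.$$
*For $I=[-4,4]$, the threshold for $m$ is independent of $\xi$.*

*Proof.* Put $T=T_\xi$ and $g=\sum_{w\in F}g_w$. Then $g\le C_*$, and $g\ge10\delta$ on $\Delta$, where $\delta=cP$.

Let $m'<m$ be the largest integer for which the right side of (11) is at most $\delta/C_*$. Then
$$\Phi_{m'}(\xi)\ge\Phi_m(\xi)+\log P-O_\phi(1).\tag{13}$$
Since $P\ge e^{-Cn}$, we have $m-m'=O_\phi(n)$.

Put $R=C_0y_{m'}(\xi)$. Apply Lemma 10 at depth $m'$, with error $\delta/C_*$, to the leaves that respect $I$. By Fubini's theorem,
$$dd^cM\wedge T=0\quad\text{on }U\times D_R.$$
By (8) and (11), $M_0\le\delta/C_*$ on $D_{y_m(\xi)}$. Define
$$v=\max\{0,\ g(u)+\delta|s|/R-C_*M(u,s)-3\delta\}.$$
Then $v\le\max\{0,g-C_*M_0-\delta\}$, so $v$ has compact support in $U\times D_R$. Also $v\ge5\delta$ on $\Delta\times D_{y_m(\xi)}$.

Write $v=\max(v_1,v_2)-v_2$, where $v_1=\delta|s|/R$ and $v_2=C_*M+3\delta-g$. Both are continuous and plurisubharmonic on $U\times D_R$. Therefore
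$$dd^cv\wedge T\ \ge\ \mathbf 1_{\{v>0\}}\frac\delta R\,dd^c|s|\wedge T-\sum_{w\in F}\beta_w\wedge T.$$
Multiply by $g_0$ and integrate by parts, using $dd^cg_0=-\beta_0$ on $U$. This gives
$$\int v\,\beta_0\wedge T+\frac\delta R\int_{\{v>0\}}g_0\,dd^c|s|\wedge T\ \le\ \sum_{w\in F}\int_{U\times D_R}g_0\,\beta_w\wedge T.$$

The left side is at least $cP\,E(\xi,y_m(\xi))$. On the right, $g_0\le Cp_w$ on $\operatorname{supp}\beta_w$, and $\beta_w\le Cy_w^{-2}dd^c|u|^2$. Since $\sum p_w=P$, some $w\in F$ satisfies
$$E(\xi,y_m(\xi))\le Cy_w^{-2}\int_{\operatorname{supp}\beta_w\times D_R}T\wedge dd^c|u|^2.\tag{14}$$

Let $(u',s')$ be the coordinates of the image under $f^n$ in the chart $\xi w$. For $m$ large, (7) maps the domain of integration into $\Delta\times D_{R'}$, where $R'=Cy_wR$. There
$$dd^c|u|^2\le3y_w^2\,dd^c|u'|^2+C_n\,dd^c|s'|^2\le3y_w^2\,dd^c(|u'|^2+|s'|).$$
The last step holds for large $m$ because $dd^c|s'|^2\le4R'\,dd^c|s'|$. Since $T^+=d^{-n}f^{n*}T^+$, inequality (14) gives
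$$E(\xi,y_m(\xi))\le Cd^{-n}E(\xi w,R'),$$
with $C$ independent of $n$. Choose $n_0$ with $Cd^{-n_0}\le1$.

Finally, $R'\le y_{m_1}(\xi w)$ for some $m_1=m'+n-O(1)$. The inequality for $\Phi_{m_1}$ follows from (13) and the identity $\Phi_{m'+n}(\xi w)=\Phi_{m'}(\xi)+\Phi_n(\xi w)$.

For $I=[-4,4]$, every requirement on $m$ above is uniform in $\xi$, by (A1) and the bound $P\ge e^{-Cn}$. ∎

### 5.6. Recurrence

Write $h=h(\nu)$ and $\kappa=\kappa(K^u,\nu)$. Fix $\varepsilon>0$, then $\phi$ as in §5.2, and then a large $n$. For small $t>0$, define
$$H_t(\xi)=\max\{\Phi_m(\xi):\ E(\xi,y_m(\xi))\ge t\}.$$
This function is finite and measurable. By (10), the maximizing $m$ tends to infinity as $t\to0$, uniformly in $\xi$.

For $x\in\Lambda$ with past $\xi$ and next $n$ letters $w$, put
$$\mathcal D_t(x)=H_t(\xi w)-H_t(\xi).$$
Apply Lemma 11 with $I=[-4,4]$ and $F=\{w\}$. For small $t$ and every $x$,
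$$\mathcal D_t\ge\Phi_n(\xi w)-C_1n.\tag{15}$$
As $n$ is large, $C_1$ can be taken independent of $\varepsilon$ and $\phi$.

Thus $\mathcal D_t$ is a coboundary for $f^n$ that is bounded below. It follows that
$$\int\mathcal D_t\,d\nu\le0.\tag{16}$$
Otherwise Birkhoff's theorem would make $H_t$ tend to infinity along a set of orbits of positive measure, contradicting Poincaré recurrence.

We now improve (15) for most $x$. Call $(\xi,w)$ *typical* if:

1. the conditional probability of $w$ given $\xi$ is at most $e^{-n(h-\varepsilon)}$;
2. some subharmonic function $q_w:D_5\to[0,1]$ vanishes on $K^u(x_\xi)$ and exceeds $e^{-n(\kappa+\varepsilon)}$ somewhere in $D(a_w,y_w)$.

For large $n$, typical pairs have total measure at least $1-\varepsilon$. For the first condition this is the Shannon–McMillan–Breiman theorem. For the second it is the definition of $\kappa$, since the coordinate of $x$ is within $y_w/10$ of $a_w$ and $y_w\asymp|\lambda_n(x)|^{-1}$.

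Fix $\xi$ satisfying (A2). By upper semicontinuity, the finitely many functions $(q_w-\frac12e^{-n(\kappa+\varepsilon)})_+$ vanish on a common neighbourhood of $K^u(x_\xi)\cap[-4,4]$. Choose an admissible $I$ in this neighbourhood. Lemma 9(b) gives $p_w\ge ce^{-n(\kappa+\varepsilon)}$ for every typical $w$.

Let $F$ be any set of typical words of conditional probability at least $\varepsilon$. Then $|F|\ge\varepsilon e^{n(h-\varepsilon)}$. As $n$ is large,
$$\log P-C_\phi'\ge n(h-\kappa-3\varepsilon).$$
By Lemma 11, for all small $t$, some $w\in F$ satisfies
$$\mathcal D_t\ge\Phi_n(\xi w)+n(h-\kappa-3\varepsilon).\tag{17}$$

There are only finitely many sets $F$. So, for small $t$ depending on $\xi$, the typical words violating (17) have conditional probability less than $\varepsilon$. By Fatou's lemma, (17) fails on a set of measure at most $2\varepsilon+o(1)$ as $t\to0$.

Use (15) on that set and (17) elsewhere. Then (16) gives
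$$0\ge\int\phi\,d\nu+h-\kappa-C_2\varepsilon\ge\kappa(L^s_\Lambda,\nu)+h-\kappa-(C_2+1)\varepsilon,$$
with $C_2$ independent of $\varepsilon$. Letting $\varepsilon\to0$ proves Proposition 8, and hence Theorem 1. ∎

## 6. Proofs of the corollaries

*Proof of Corollary 2.* Suppose the surface is not rational. By Cantat's classification [Ca2], it has a unique minimal model $X_0$, which is a torus, a K3 surface or an Enriques surface. The automorphism and the real structure descend to $X_0$. An ergodic measure of positive entropy does not charge the exceptional curves, so $\rho=1$ on $X_0$ as well.

On a torus, the unique measure of maximal entropy is Haar measure, so $\rho<1$. The K3 case is Theorem 1.

If $X_0$ is Enriques, the preimage of $X_0(\mathbb R)$ in the K3 cover is the union of the fixed loci of the two lifts of complex conjugation. A lift with a fixed point is an involution, and it commutes with the square of a lift of $f$. Finite covers preserve entropy, so Theorem 1 again gives a contradiction. ∎

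*Proof of Corollary 3.* Saddle periodic points equidistribute towards $\mu$ [Ca2], [Du]. Since $X(\mathbb R)$ is closed and $\mu$-null, the first assertion follows.

Let $g$ be the Cayley–Oguiso automorphism and $H$ the hyperplane class. By [FGGL, §1], $g$ has no periodic curves and
$$g^*H+(g^{-1})^*H=18H.$$
This relation gives $H$ a canonical semipositive adelic metric [Kaw]. Its height is non-negative and vanishes on periodic points. Its archimedean curvature is a positive combination of $T^+$ and $T^-$, so the associated probability measure is $\mu$.

If the invariant set of totally real periodic points were infinite, it would be Zariski dense. By Yuan's theorem [Yu], the Galois orbits of a generic sequence in it would equidistribute towards $\mu$. This would give $\mu(X(\mathbb R))=1$, contrary to Theorem 1. ∎

The proof gives no explicit lower bound for $1-\rho(f)$. We do not know whether $\rho$ can be arbitrarily close to $1$ on K3 surfaces.

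## References

[Ai] H. Aikawa, *Boundary Harnack principle and Martin boundary for a uniform domain*, J. Math. Soc. Japan 53 (2001).

[An] D. V. Anosov, *Extension of zero-dimensional hyperbolic sets to locally maximal ones*, Mat. Sb. 201 (2010).

[BK] E. Bedford, K. Kim, *Dynamics of rational surface automorphisms: linear fractional recurrences*, J. Geom. Anal. 19 (2009).

[BLS] E. Bedford, M. Lyubich, J. Smillie, *Polynomial diffeomorphisms of $\mathbb C^2$. IV*, Invent. Math. 112 (1993).

[Ca1] S. Cantat, *Dynamique des automorphismes des surfaces K3*, Acta Math. 187 (2001).

[Ca2] S. Cantat, *Dynamics of automorphisms of compact complex surfaces*, in Frontiers in Complex Dynamics, Princeton, 2014.

[Ca3] S. Cantat, *Automorphisms and dynamics: a list of open problems*, Proc. ICM 2018.

[Cao] J. Cao, *Dynamics on projective K3 surfaces: Herman rings*, arXiv:2609.38013.

[Co] E. Cohen, *A real K3 automorphism with most of its entropy in the real part*, arXiv:2506.03479.

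[DK] J. Diller, K. Kim, *Entropy of real rational surface automorphisms*, arXiv:1710.07665.

[DS] T.-C. Dinh, N. Sibony, *Green currents for holomorphic automorphisms of compact Kähler manifolds*, J. Amer. Math. Soc. 18 (2005).

[Du] R. Dujardin, *Laminar currents and birational dynamics*, Duke Math. J. 131 (2006).

[FGGL] D. Festi, A. Garbagnati, B. van Geemen, R. van Luijk, *The Cayley–Oguiso automorphism of positive entropy on a K3 surface*, arXiv:1208.1016.

[Ka] A. Katok, *Lyapunov exponents, entropy and periodic orbits for diffeomorphisms*, Publ. Math. IHÉS 51 (1980).

[Kaw] S. Kawaguchi, *Canonical heights, invariant currents, and dynamical eigensystems of morphisms for line bundles*, J. Reine Angew. Math. 597 (2006).

[Mo1] A. Moncet, *Real versus complex volumes on real algebraic surfaces*, arXiv:1106.2074.

[Mo2] A. Moncet, *Géométrie et dynamique sur les surfaces algébriques réelles*, thesis, arXiv:1207.0390.

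[Ne] S. Newhouse, *Continuity properties of entropy*, Ann. of Math. 129 (1989).

[Po] Ch. Pommerenke, *Uniformly perfect sets and the Poincaré metric*, Arch. Math. 32 (1979).

[SD] B. Saint-Donat, *Projective models of K3 surfaces*, Amer. J. Math. 96 (1974).

[Yu] X. Yuan, *Big line bundles over arithmetic varieties*, Invent. Math. 173 (2008).
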